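# Complete noncompact Einstein four-manifolds with SU(2) symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the complete Ricci-flat four-manifolds of cohomogeneity one under a compact group, proving a conjecture of Q. S. Wang. For negative Einstein constant, we show that every complete SU(2)-invariant metric of cohomogeneity one is asymptotically real or complex hyperbolic, and we give a necessary and sufficient condition for completeness. On $\mathcal O(-4)$ we solve the Dirichlet problem at infinity for every invariant conformal class. On $\mathcal O(-2)$ we determine the moduli space exactly and prove uniqueness for the Dirichlet problem. No computer assistance is used.

## 1. Introduction

An Einstein four-manifold of cohomogeneity one under SU(2) has the form
$$g=dt^2+a_1^2\sigma_1^2+a_2^2\sigma_2^2+a_3^2\sigma_3^2,\qquad d\sigma_1=\sigma_2\wedge\sigma_3\ \text{ and cyclically}.$$
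We write $\mathrm{Ric}=-\lambda g$ and assume $\lambda\ge0$.

### Previous results

The closed case was settled in 2026 by Broder [Br], with some cases supplied by Donovan [D2]. In the noncompact case, classifications were known under an additional hypothesis: U(2) symmetry [BB], the Kähler condition [DS], or half conformal flatness [GP, AH, Hi]. In particular, Hitchin [Hi] filled the left-invariant conformal structures on $S^3$ by half conformally flat metrics on the ball.

Without such a hypothesis, the existence results on the line bundles $\mathcal O(-n)\to S^2$ were local in the parameters. Donovan [D1] perturbed the U(2)-invariant metrics. Wang [W] gave a computer-assisted proof of completeness near one further point of the parameter plane for $\mathcal O(-4)$. He asked where the boundary of the complete region lies and what happens there. He also conjectured that the known Ricci-flat examples are the only ones [W, Table 1]. For recent general results on Ricci-flat four-manifolds, including uniqueness on $\mathbb R^4$, see [LZ].

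### Results

**Theorem A.** *Let $(M^4,g)$ be complete, Ricci-flat and not flat, with an isometric cohomogeneity one action of a compact Lie group. Then its universal cover is homothetic to the Riemannian Schwarzschild, Taub–NUT, Taub-bolt, Eguchi–Hanson or Atiyah–Hitchin manifold.*

There is no assumption on curvature decay, volume growth or holonomy.

In the remaining theorems $\lambda=3$. We distinguish two kinds of end. In both, the convergence is exponential and includes derivatives.

* **Poincaré–Einstein (PE):** $e^{-t}a_i\to\alpha_i>0$. The metric is conformally compact, with conformal infinity $[\sum\alpha_i^2\sigma_i^2]$.
* **Asymptotically complex hyperbolic (ACH)** [Bi]: after relabelling, $e^{-\sqrt2t}a_1\to\alpha_1$ and $e^{-t/\sqrt2}a_j\to\alpha_j>0$ for $j=2,3$, with $\alpha_1=\sqrt2\alpha_2\alpha_3$.

Call a maximal solution of the Einstein equations *regular* if it closes up smoothly on a singular orbit at $t=0$. For $\{i,j,k\}=\{1,2,3\}$ put
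$$B_i=\dot a_i-\frac{a_j^2+a_k^2-a_i^2}{2a_ja_k}.$$

**Theorem B.** *A complete simply connected Einstein four-manifold with $\lambda=3$, of cohomogeneity one under SU(2), is $\mathbb R^4$ or some $\mathcal O(-n)$, and is PE or ACH. A regular solution is*

* *complete and PE if all three $B_i$ are positive at some time;*
* *incomplete if two of the $B_i$ are negative at some time;*
* *complete and ACH in all other cases.*

On $\mathcal O(-n)$, let $a_1$ be the function that vanishes on the zero section. The regular solutions are parametrised by $h>0$ and $p\in\mathbb R$, where
$$a_2(0)=a_3(0)=h,\qquad u:=\log(a_2/a_3)=p\,(t/h)^{4/n}(1+o(1)).$$
The solutions with $p=0$ are the U(2)-invariant ones, and $p=0$ is forced unless $n\in\{1,2,4\}$. Changing the sign of $p$ exchanges $a_2$ and $a_3$. On $\mathbb R^4$ all regular solutions are half conformally flat (Lemma 2.1). So the three cases $n=1,2,4$ are the ones that [BB, Hi] leave open.

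**Theorem C** ($n=4$).

1. *Every SU(2)-invariant conformal class on $SU(2)/\mathbb Z_4$ is the conformal infinity of an invariant PE metric on $\mathcal O(-4)$.*
2. *The solution is PE if $h^2+p^2\ge1$ and $3p^2<1$. On the whole arc $h^2+p^2=1$ it is PE and half conformally flat.*
3. *Along any sequence of complete solutions with $h\to0$, we have $|p|\to1$, and $h^{-2}g$ converges to the Atiyah–Hitchin metric.*

Wang's parameter $b_1$ is $p/2$. His point $(h,p)=(1.5,0.2)$ therefore lies in the interior of the region in (2).

**Theorem D** ($n=2$). *The solution is complete if and only if $|p|\le 3h^2/4$. In the case of equality it is Kähler and ACH. In the case of strict inequality it is PE, and it is determined among these solutions by its conformal infinity.*

The Kähler metrics here are those of [DS].

**Theorem E.** *For $n\in\{1,4\}$ and every $h>0$, the set of $p$ giving a complete solution is compact and contains an open interval of PE solutions. Its largest element gives an ACH metric that is neither Kähler nor half conformally flat. For $n=1$, the map from PE solutions to their conformal infinities is proper and not surjective.*

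We do not prove uniqueness in Theorem C(1). For $n=1,4$ the boundary of the PE region is characterised by Theorem B, but we have no closed formula for it.

We use the connection and curvature variables on $\Lambda^\pm$. These go back to [GP]. Their invariant sign cones, together with a maximum principle for the ratios $a_i/a_j$, are the main tools of [Br, D2]. The main new ingredients are the completeness criterion in §3, the analysis of ends in §§4–5, and a comparison identity for pairs of solutions in §6.

## 2. Preliminaries

A complete noncompact SU(2)-manifold of cohomogeneity one retracts onto an orbit, so its fundamental group is finite. Its universal cover is $\mathbb R\times S^3$, $\mathbb R^4$ or $\mathcal O(-n)$ with $n\ge1$. An invariant Einstein metric has the diagonal form above by [Da] and [D1, Theorem 3.1].

Throughout, $\{i,j,k\}=\{1,2,3\}$. The letters $c,C,\delta$ denote positive constants that may change from line to line.

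### The equations

Put
$$V=a_1a_2a_3,\quad E_i=a_ja_k,\quad m_i=\frac{a_i}{E_i}=\frac{a_i^2}{V},\quad \nu_i=\frac{m_j+m_k-m_i}2,\quad Y_i=\frac{\dot a_i}{a_i},\quad H=\sum Y_i .$$
The orbits have Ricci eigenvalues $R_i=2\nu_j\nu_k=\frac12\big(m_i^2-(m_j-m_k)^2\big)$. The Einstein equations are
$$(VY_i)^{\cdot}=V(R_i+\lambda),\tag{1}$$
$$\sum_{j<k} Y_jY_k=\lambda+\sum_{j<k}\nu_j\nu_k.\tag{2}$$
They imply
$$\dot H=\lambda-|Y|^2\le\lambda-H^2/3,\tag{3}$$
$$\big(V(Y_i-Y_j)\big)^{\cdot}=V(R_i-R_j)=V(m_i-m_j)(m_i+m_j-m_k).\tag{4}$$
Solutions are real analytic. We write $T$ for the right endpoint of the maximal interval of existence. A regular solution is complete exactly when $T=\infty$.

Next put
$$v_i=Y_i+\nu_i,\quad w_i=Y_i-\nu_i,\quad A_i=a_iv_i,\quad B_i=a_iw_i,$$
$$P_i=\frac{A_jA_k-A_i}{E_i},\qquad Q_i=\frac{B_jB_k+B_i}{E_i}.$$
Up to sign, $A_i$ and $B_i$ are the connection coefficients of the two bundles $\Lambda^\pm$. The eigenvalues of the curvature operator on these bundles are $-P_i$ and $-Q_i$. Direct differentiation using (1) and (2) gives the following (see also [Br, §2]):
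$$\dot A_i=a_iP_i,\qquad \dot B_i=a_iQ_i=m_i(B_i+B_jB_k),\qquad \sum P_i=\sum Q_i=\lambda,\tag{5}$$
$$\dot P_i=v_k(P_j-P_i)+v_j(P_k-P_i),\qquad \dot Q_i=w_k(Q_j-Q_i)+w_j(Q_k-Q_i).\tag{6}$$

### Initial conditions

We use the standard local theory [EW, VZ], summarised in [W, §1.2]. On $\mathbb R^4$, $a_i=t/2+O(t^3)$. On $\mathcal O(-n)$,
$$a_1^2=\tfrac{n^2}4t^2+t^4\phi_1(t^2),\qquad a_{2,3}^2=\phi_2(t^2)\pm t^{4/n}\phi_3(t^2),$$
with $\phi_i$ smooth and $\phi_3=0$ unless $n\in\{1,2,4\}$. Each admissible $(\lambda,h,p)$ gives exactly one regular solution.

This solution depends continuously on $(\lambda,h,p)$. Indeed, the functions $\log(a_1/t)$, $\log E_1$, $t^{-4/n}u$ and their $t\partial_t$-derivatives satisfy a regular singular system whose indicial roots are $0,-1,-8/n$. None is a positive integer, so [FH, Theorem 4.7] applies.

The functions $P_i,Q_i$ are smooth up to $t=0$, being curvature components in a parallel frame. On $\mathbb R^4$ we have $A(0)=(1,1,1)$ and $v_i\sim2/t$, so (6) forces $P_i(0)=\lambda/3$. On $\mathcal O(-n)$ the expansions give
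$$A(0)=(1+\tfrac n2,0,0),\qquad P_1(0)=-\frac{n+2}{2h^2},$$
and
$$\begin{aligned}
n\ne4:&\quad B(0)=(\tfrac n2-1,0,0),& Q_1(0)&=\frac{n-2}{2h^2},\\
n=4:&\quad B(0)=(1,p,-p),& Q_1(0)&=\frac{1-p^2}{h^2}.
\end{aligned}\tag{7}$$
Since $tv_1\to1+2/n$ and $tw_1\to1-2/n$, equation (6) forces $P_2(0)=P_3(0)$, and also $Q_2(0)=Q_3(0)$ if $n\neq2$.

For $n=2$ we use the general identity
$$w_2-w_3=\dot u+m_2-m_3=\dot u+\frac{2\sinh u}{a_1}.\tag{8}$$
Comparing the terms of order $t$ gives
$$Q(0)=\Big(0,\ \frac\lambda2+\frac{2p}{h^2},\ \frac\lambda2-\frac{2p}{h^2}\Big)\qquad(n=2).\tag{9}$$

### Four lemmas

**Lemma 2.1.** *Either two of the $B_i$ vanish identically, or $B_1B_2B_3$ has at most one zero. At such a zero exactly one $B_i$ changes sign, and the product passes from negative to positive. The same holds for $A$.*

*On a regular solution, all $A_i$ are positive for $t>0$, and $\min_l P_l(0)\le P_i\le\max_l P_l(0)$. In particular $P_i\equiv\lambda/3$ on $\mathbb R^4$.*

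*Proof.* By (5), the pair $(B_j,B_k)$ satisfies a homogeneous linear system. So if both vanish at one time, they vanish identically. Otherwise, at a zero of $B_i$ we have $(B_1B_2B_3)^\cdot=m_iB_j^2B_k^2>0$. The argument for $A$ is the same.

On a regular solution the $A_i$ are positive for small $t>0$; on $\mathcal O(-n)$ this is because $P_2(0)=P_3(0)>0$. Hence they stay positive. The bounds on $P$ follow from (6) and the maximum principle. ∎

**Lemma 2.2.** *If $H$ is bounded below near $T$, then $T=\infty$. If $T=\infty$, then $H\ge-\sqrt{3\lambda}$, and both $H$ and $\int_t^{t+1}|Y|^2$ are bounded as $t\to\infty$. In that case each $a_i$ varies by a bounded factor on unit intervals.*

*Proof.* Suppose $H$ is bounded below and $T<\infty$. Then (3) bounds $\int^T|Y|^2$, so the $\log a_i$ are bounded. By (1) the $Y_i$ are bounded too, and the solution extends, a contradiction. The other statements follow from (3) by Riccati comparison and integration. ∎

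Say that $a_i$ *leads* on an interval if $a_i\ge a_j,a_k$ there.

**Lemma 2.3.**

(a) *While $a_i$ leads, $V(Y_i-Y_j)$ is nondecreasing and $R_i\ge 1/(2a_i^2)$. On a regular solution the leader satisfies $VY_i>\lambda\int_0^tV$.*

(b) *Some $a_i$ leads on a final interval $(t_0,T)$. The limits $\rho_j=\lim_{t\to T} a_i/a_j\in[1,\infty]$ exist. If $\rho_j=1$, then $Y_i\le Y_j$ on $(t_0,T)$.*

(c) *On $\mathcal O(-n)$ with $p\ge0$, the function $a_2$ leads initially. While it leads, $Y_2\ge Y_3$, strictly if $p>0$. If the lead changes, it passes to $a_1$, and $a_1/a_2$ and $a_1/a_3$ increase strictly from then on. In particular $(\max_l a_l)/a_3$ is nondecreasing.*

*Proof.* (a) The first claim follows from (4). If $m_i\ge m_j\ge m_k$, then
$$2R_i\ge m_j^2-(m_j-m_k)^2\ge m_jm_k=a_i^{-2}.$$
On a regular solution, $V(\log\max_l a_l)^\cdot$ starts at $0$ and can only jump upwards. Now integrate (1).

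(b) By analyticity the lead changes at isolated times, if identical functions are counted as one. Suppose it passes from $a_j$ to $a_i$. Then $Y_i\ge Y_j$ at that time, and by (a), $Y_i>Y_j$ afterwards for as long as $a_i$ leads. A second change must therefore pass the lead to $a_k$, at a time when $Y_k\ge Y_i>Y_j$. By (a), $a_k$ then leads forever. The remaining claims follow from the monotonicity of $V(Y_i-Y_j)$.

(c) The function $V(Y_2-Y_3)$ vanishes at $t=0$, so the argument of (b) applies. ∎

**Lemma 2.4.** *Let $n=4$ and $p>0$. On the initial interval where $B$ has signs $(+,+,-)$, both $Q_3-Q_1$ and $Q_2-Q_3$ have the sign of $\lambda h^2-3(1-p^2)$. If this number is zero, then $Q_i\equiv\lambda/3$, and this last statement also holds for $p=0$.*

*Proof.* Put $X=Q_3-Q_1$ and $W=Q_2-Q_3$. Then (6) reads
$$\dot X=-(2w_2+w_3)X+(w_1-w_3)W,\qquad \dot W=(w_2-w_3)X-(2w_1+w_3)W .$$
The off-diagonal coefficients are positive. Also $W(0)=0$ and $2h^2X(0)=\lambda h^2-3(1-p^2)$. Near $t=0$, $w_1$ is positive and $w_2,w_3$ are bounded.

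If $X(0)\ne0$, an integrating factor shows that $W$ has the sign of $X(0)$ for small $t>0$. The common sign is then preserved.

If $X(0)=0$, put $q_i=Q_i-\lambda/3$. Then $q(0)=0$, and near $t=0$
$$(|q|^2)^\cdot=-2\sum_k w_k(q_i-q_j)^2\le C|q|^2 .$$
Hence $q\equiv0$. ∎

## 3. The completeness criterion

Put $Z=B_2B_3/a_1^2$. By (5), $(\log|B_2|)^\cdot=m_2+w_1w_3/w_2$, and similarly for $B_3$. Also $2Y_1=2w_1+m_2+m_3-m_1$. Hence, wherever $Z>0$,
$$(\log Z)^\cdot=m_1+w_1\frac{(w_2-w_3)^2}{w_2w_3},\qquad E_1Z=\frac{w_2w_3}{m_1^2}.\tag{10}$$

**Proposition 3.1.** *Let $\lambda\ge0$. A regular solution is complete if and only if there is no time at which two of the $B_i$ are negative. Moreover $H>0$ at every time when at most one $B_i$ is negative.*

*Proof.* We use that all $v_i>0$, and relabel the indices freely.

Suppose $w_1,w_2\ge0$ at some time. Then $Y_l>0$ and $Y_l\ge|\nu_l|$ for $l=1,2$. If $Y_3\ge0$, then $H>0$. If $Y_3<0$, then $\nu_3>0$, and (2) gives
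$$Y_3(Y_1+Y_2)=\lambda+\nu_1\nu_2+\nu_3m_3-Y_1Y_2>-2Y_1Y_2 .$$
So $H(Y_1+Y_2)>Y_1^2+Y_2^2$, and again $H>0$. If this happens at all times, Lemma 2.2 gives completeness.

Conversely, suppose $B_2,B_3<0$ at $t_0$. If $B_1<0$ as well, then $|Y_i|<\nu_i$ for all $i$, which contradicts (2). So $B_1(t_0)\ge0$, and by Lemma 2.1 the signs of $B$ are $(+,-,-)$ on $(t_0,T)$.

On this interval $Y_1>0$, and $0<-w_j<2\nu_j$ for $j=2,3$. Since $\nu_2+\nu_3=m_1$, we get $w_2w_3<m_1^2$, that is, $Z<1/E_1$. By (10),
$$\dot Z\ge m_1Z=\frac{a_1Z}{E_1}\ge a_1(t_0)Z^2 .$$
As $Z>0$, this forces $T<\infty$. ∎

In particular, **completeness is a closed condition on $(\lambda,h,p)$**.

## 4. Ends: proof of Theorem B

**Proposition 4.1.** *Let $\lambda=3$. Every solution with $T=\infty$, regular or not, is PE or ACH.*

*Proof.* Relabel so that $a_1$ leads for large $t$. We use Lemma 2.2 throughout.

*Step 1: exponential volume growth.* Integrate $\dot Y_i=R_i+3-HY_i$ against translates of a fixed bump function. Since $R_1$ and $R_1-R_j$ are nonnegative, we get
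$$\int_t^{t+1}R_1\le C,\qquad\int_t^{t+1}(R_1-R_j)\le C.\tag{11}$$
By Lemma 2.3(a), $a_1$ is therefore bounded away from zero.

If $Y_1\le0$ for all large $t$, then $Y_1$ is integrable. This is incompatible with $\dot Y_1\ge3-C|Y_1|$. So $Y_1(t_0)>0$ for some large $t_0$, and then $VY_1\ge3s$, where $s=\int_{t_0}^tV$.

Integrating this over $[t,t+1]$ gives $s\le CV$. Also $V\le Cs$ for $t\ge t_0+1$. Since $\dot s=V$, we obtain
$$cs\le V\le Cs,\qquad V(t')\le Ce^{-\delta(t-t')}V(t)\quad(t_0+1\le t'\le t).\tag{12}$$

*Step 2: either $m\to0$, or $m$ is bounded and $R_1-R_j\ge cm_1^2$ for $j=2,3$.* If $\rho_2,\rho_3>1$, then (4) gives $R_1-R_j\ge cm_1^2$ for large $t$, and (11) bounds $m_1$.

Otherwise, say $\rho_2=1$. Then $V(Y_1-Y_2)$ is nondecreasing and nonpositive, so $\int^\infty V(R_1-R_2)<\infty$. By (4),
$$R_1-R_3=(m_1-m_3)(m_1-m_2)+(m_1-m_3)m_3\le R_1-R_2+a_2^{-2}.$$
For large $t$ we have $2a_2\ge a_1\ge V^{1/3}$. So (12) gives $V(Y_1-Y_3)\le CV^{1/3}$. Thus $\rho_3<\infty$, and $m_i=O(V^{-1/3})\to0$.

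In both cases $m$ is bounded. By (1) and (12), so is $Y$.

*Step 3: if $\liminf m_1=0$, the end is PE.* Choose $t_\ell\to\infty$ with $m_1(t_\ell)\to0$. For each fixed $L$, we then have $m\to0$ uniformly on $[t_\ell-L,t_\ell]$. By (4) and (12), $(Y_i-Y_j)(t_\ell)\to0$. By (2) and $Y_1>0$, it follows that $Y(t_\ell)\to(1,1,1)$.

The pair $(m,Y)$ solves the autonomous system
$$\dot m_i=m_i(2Y_i-H),\qquad \dot Y_i=R_i+3-HY_i.\tag{13}$$
The point $m=0$, $Y=(1,1,1)$ is a sink, with eigenvalues $-1,-1,-1,-3,-3,-6$. So the solution converges to it exponentially, and $e^{-t}a_i\to\alpha_i>0$.

By (13), $e^{2t}(Y_i-1)$ and $e^{2t}\dot Y_i$ converge. Hence $e^{-2t}g$ is a $C^2$ compactification in the coordinate $e^{-t}$. By [CDLS], a four-dimensional Einstein metric with a $C^2$ compactification and smooth conformal infinity has a smooth compactification.

*Step 4: if $m_1\ge c$, the end is ACH.* Write $\varepsilon$ for any term that is $O(e^{-\delta t})$. By Step 2, (4) and (12), we have $Y_1-Y_j\ge c$ for large $t$. Thus $m_2,m_3=\varepsilon$. Applying (4) and (12) again gives $Y_2-Y_3=\varepsilon$. With $y=(Y_2+Y_3)/2$, equations (2) and (13) become
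$$2Y_1y+y^2=3-\tfrac14m_1^2+\varepsilon,\qquad \dot y=Y_1y-y^2-\tfrac14m_1^2+\varepsilon,\qquad\dot m_1=m_1(Y_1-2y).$$
So the bounded function $\zeta=y/m_1$ satisfies
$$\dot\zeta=m_1\big(\zeta^2-\tfrac14\big)+\varepsilon .$$
Since $c\le m_1\le C$ and both roots are simple, $\zeta$ converges exponentially to $\pm\frac12$.

The first equation then gives $H=\pm(3/m_1+m_1/2)+\varepsilon$, and (12) selects the plus sign. Hence $Y_1=3/m_1-m_1/2+\varepsilon$ and $\dot m_1=3-\frac32m_1^2+\varepsilon$. Therefore $m_1\to\sqrt2$, $Y_1\to\sqrt2$ and $Y_2,Y_3\to1/\sqrt2$, all exponentially. This is the ACH condition. ∎

*Proof of Theorem B.* On a PE end, all $A_i$ and $B_i$ are eventually positive.

On an ACH end with leader $a_1$, we have $v\to(1/\sqrt2,\sqrt2,\sqrt2)$ and $w\to(3/\sqrt2,0,0)$. We claim that for large $t$,
$$A_1,A_2,A_3>0,\qquad B_1>0,\qquad B_2B_3\le0.\tag{14}$$
Only the last inequality needs proof. If it failed at a time when $B_1>0$, then by Lemma 2.1 and (10), $Z$ would be positive and increasing from then on. But $E_1Z\to0$ and $E_1\to\infty$.

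Now consider a regular solution. If all $B_i$ are positive at some time, they remain so. Then $H>0$ from that time on, so $T=\infty$, and by (14) the end is PE. If two $B_i$ are negative at some time, the solution is incomplete by Proposition 3.1. In all other cases it is complete and not PE, hence ACH.

The manifold is noncompact by Bochner's theorem, so it remains to exclude $\mathbb R\times S^3$. Reversing $t$ exchanges $A$ and $-B$. Applying Proposition 4.1 to the end $t\to-\infty$ therefore shows that all $B_i<0$ there. By Lemma 2.1, two of them remain negative for all $t$. This is impossible on a PE or ACH end at $+\infty$. ∎

It follows that the set $\mathcal C_n$ of PE parameters $(h,p)$ is open, and that its boundary points in $\{h>0\}$ are ACH. Convergence to the sink of (13) is locally uniform in the parameters. So the boundary map
$$\Pi:\mathcal C_n\to\mathbb R^2,\qquad \Pi(h,p)=\Big(\log\frac{\alpha_2\alpha_3}{\alpha_1^2},\ \log\frac{\alpha_2}{\alpha_3}\Big),$$
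is continuous.

## 5. Ricci-flat metrics: proof of Theorem A

We may assume that the group is connected and acts effectively. If $M$ is compact, its Killing fields are parallel, so $g$ is flat. If the group is a torus, $g$ is locally a Kasner metric. The curvature of a non-flat Kasner metric blows up at finite distance along a normal geodesic, so this case does not occur.

Otherwise some subgroup is locally isomorphic to SU(2). If its principal orbits are two-dimensional, Birkhoff's theorem shows that $g$ is locally Schwarzschild. Completeness forces positive mass, and analytic continuation identifies the universal cover.

So let SU(2) act with cohomogeneity one, with $M$ simply connected and $\lambda=0$. On $\mathbb R\times S^3$, Lemma 2.2 applied in both directions gives $H=0$. Then $Y=0$ and all $R_i=0$, contrary to Lemma 2.3(a). Hence the solution is regular and $0\le H\le3/t$. In particular $c\le V\le Ct^3$ for $t\ge1$.

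**Claim.** *If $a_i$ is the final leader, then $\rho_j=1$ for some $j\ne i$.*

Suppose not. For large $t$, the quantities $R_i$, $R_i-R_j$ and $R_i-R_k$ all lie between $cm_i^2$ and $Cm_i^2$. Since $Vm_i^2\ge V^{1/3}\ge c$, the integral $I=\int_1^tVm_i^2$ tends to infinity. By (1) and (4), each of $VY_i$, $V(Y_i-Y_j)$ and $V(Y_i-Y_k)$ is comparable to $I$ for large $t$.

It follows that $a_i\to\infty$: otherwise $V$ is bounded and $Y_i\to\infty$, which is absurd. Since $Y_i-Y_j$ and $Y_i-Y_k$ are at least $cY_i$, we get $\rho_j=\rho_k=\infty$. But then
$$(VH)^\cdot=V\sum_l R_l=-\big(\tfrac12+o(1)\big)Vm_i^2 .$$
So $VH\to-\infty$, a contradiction. This proves the claim.

**The case $\mathbb R^4$.** Let $a_1$ lead near $t=0$. Both functions $V(Y_1-Y_j)$ start at zero, so both ratios $a_1/a_j$ are nondecreasing and $a_1$ leads forever. By the claim, $a_1\equiv a_j$ for some $j\neq1$. The metric is U(2)-invariant, hence flat or Taub–NUT [GP, BB].

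**The case $\mathcal O(-n)$ with $p=0$.** For $n\ge3$, (7) gives $Q_2(0)=Q_3(0)<0$. So $B_2,B_3<0$ for small $t$, and the solution is incomplete. For $n=1,2$ the solution is unique up to scale, so it is Taub-bolt or Eguchi–Hanson respectively.

Now let $p>0$. The claim and Lemma 2.3(b),(c) show that $a_2$ leads for all $t$, and that
$$a_1/a_2\to1,\qquad \lim a_3/a_2<1,\qquad Y_1\ge Y_2>Y_3.\tag{15}$$
The $B_i$ cannot all be positive, because $\sum Q_i=0$. By Lemma 2.1 and Proposition 3.1, a sign pattern with two positive entries and one negative entry must therefore persist forever.

**The case $n=1$.** By (7), the signs of $B$ are $(-,+,+)$ for small $t$, and hence for all $t$. So $\nu_1>Y_1>Y_3>\nu_3$, which means $a_3>a_1$. This contradicts (15).

**The case $n=2$.** By (9), $B_2>0>B_3$ for small $t$. Since $B_1(0)=0$ and $\dot B_1=m_1(B_1+B_2B_3)$ with $m_1$ bounded, we also have $B_1<0$. So the solution is incomplete.

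**The case $n=4$.** The signs of $B$ are $(+,+,-)$ for all $t$. Suppose $p\ne1$. By Lemma 2.4 and $\sum Q_l=0$, we have $Q_1>0>Q_2$ for all $t$ if $p<1$, and $Q_1<0<Q_2$ for all $t$ if $p>1$.

Recall that $B(0)=(1,p,-p)$ and $\dot B_l=a_lQ_l$. In either case there are $\eta>0$ and a labelling $\{i,j\}=\{1,2\}$ such that, for $t\ge1$,
$$B_i\text{ is decreasing},\qquad 0<B_i\le1-\eta,\qquad B_j\ge1 .$$
Put $F_l=E_lQ_l$. Then $\int^\infty m_i|F_i|=\int^\infty|\dot B_i|<\infty$. On the other hand, (15) gives $m_i\ge cV^{-1/3}\ge c/t$. Hence $F_i\to0$ along a sequence of times tending to infinity.

Substituting $B_3=(F_i-B_i)/B_j$, we find along this sequence
$$F_j=B_j-\frac{B_i^2}{B_j}+o(1)\ge\eta+o(1),\qquad F_3=B_i\Big(B_j-\frac1{B_j}\Big)+o(1)\ge o(1).$$
By (15),
$$0=V\sum_l Q_l=\sum_l a_lF_l\ge a_2\big(\eta+o(1)\big),$$
a contradiction.

So $p=1$, and up to scale there is at most one complete solution on $\mathcal O(-4)$. The simply connected Atiyah–Hitchin manifold [AH] is such a solution. ∎

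## 6. The bundle $\mathcal O(-2)$: proof of Theorem D

### The moduli space

Assume $p\ge0$. We use (9) and the equation $\dot B_1=m_1(B_1+B_2B_3)$, with $B(0)=0$. For small $t$, the signs of $B$ are $(+,+,+)$ if $p<3h^2/4$, and $(-,+,-)$ if $p>3h^2/4$. Both patterns persist by Lemma 2.1. By Theorem B, the first solutions are PE and the second are incomplete.

For $p=3h^2/4$, taking limits from both sides gives $B_1\equiv B_3\equiv0$. So the solution is complete and ACH. Two of the three connection forms of one of the bundles $\Lambda^\pm$ vanish. This bundle therefore has a nonzero parallel section, and the metric is Kähler.

### Uniqueness

A definite curvature operator on one of $\Lambda^\pm$ is known to give local rigidity of closed Einstein metrics [FKS]. The following argument is a global counterpart in our setting.

Let $g,\tilde g$ be PE solutions with the same conformal infinity. For both, $B_i>0$ and hence $Q_i>0$ for $t>0$. So each $B_i$ and $\tilde B_i$ increases from $0$ to $\infty$. There is therefore a unique smooth function $\varphi(t)>0$ with
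$$\sum_iE_i(t)\,d_i(t)=0,\qquad d_i(t):=\tilde B_i(\varphi(t))-B_i(t),\tag{16}$$
and $\varphi\to0$ as $t\to0$. In the next computation, quantities with a tilde are evaluated at $\varphi(t)$.

Regard $F_l=B_l+B_jB_k=E_lQ_l$ as a quadratic polynomial in $B$. Then
$$\dot E_i=a_i+a_jB_k+a_kB_j=\sum_la_l\,\frac{\partial F_l}{\partial B_i}.$$
Put $r_i=\tilde E_i/E_i$. Equation (16) says that $\sum d_i/a_i=0$. Hence
$$\sum_i\dot E_id_i=\sum_ia_i\big(\tilde F_i-F_i-d_jd_k\big)=V\Big(\sum_i\tilde Q_ir_i-3+\frac12\sum_i\frac{d_i^2}{a_i^2}\Big).$$
With $\theta=\dot\varphi\,\tilde V/V$, equation (5) gives
$$\sum_i E_i\dot d_i=V\Big(\theta\sum_i\frac{\tilde Q_i}{r_i}-3\Big).$$
These two expressions add to zero by (16). Using $\sum\tilde Q_i=3$, we obtain the comparison identity
$$(1-\theta)\sum_i\frac{\tilde Q_i}{r_i}=\sum_i\tilde Q_i\frac{(r_i-1)^2}{r_i}+\frac12\sum_i\frac{d_i^2}{a_i^2}.\tag{17}$$
Let $s=\int_0^tV$ and $\tilde s=\int_0^t\tilde V$. The function $s(t)-\tilde s(\varphi(t))$ starts at $0$ and has derivative $(1-\theta)V\ge0$. If it vanishes identically, then $\theta=r_i=1$ by (17), so $\varphi(t)=t$ and $g=\tilde g$.

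We now find its limit at infinity. Since the conformal infinities agree, there is a constant $\kappa$ such that $\xi_i(t)=\log\big(\tilde a_i(t+\kappa)/a_i(t)\big)$ and $\dot\xi_i$ decay exponentially. Subtracting the two copies of (13) gives
$$\ddot\xi_i+3\dot\xi_i+\sum_l\dot\xi_l=O(e^{-\delta t})\big(|\xi|+|\dot\xi|\big).$$
Iterating this estimate yields $|\xi|+|\dot\xi|=O(e^{-3t})$. The sum of the three equations has damping coefficient $6$, so $\sum\xi_i$ and $\sum\dot\xi_i$ are $o(e^{-3t})$. Since $w_i\to1$ and $m\to0$, it follows that
$$\sum_iE_i(t)\big(\tilde B_i(t+\kappa)-B_i(t)\big)=V\Big(\sum_i(\xi_i+\dot\xi_i)+o(e^{-3t})\Big)=o(1).$$
The function $\tau\mapsto\sum E_i(t)\tilde B_i(\tau)$ is increasing, with derivative at least $ce^{3t}$ for $|\tau-t-\kappa|\le1$. Therefore $\varphi(t)=t+\kappa+o(e^{-3t})$, and
$$\lim_{t\to\infty}\big(s(t)-\tilde s(t+\kappa)\big)=\lim_{t\to\infty}\big(s(t)-\tilde s(\varphi(t))\big)\in[0,\infty].$$
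Exchanging $g$ and $\tilde g$ changes the sign of the limit on the left. So the limit is zero, and $g=\tilde g$. ∎

## 7. The bundles $\mathcal O(-4)$ and $\mathcal O(-1)$

In this section $n\in\{1,4\}$.

### Compactness

**Lemma 7.1.** *For each $L$, the parameter $p$ is bounded on the set of complete solutions with $0\le\lambda h^2\le L$.*

*Proof.* Rescale so that $h=1$, and assume $p>0$. All constants below depend only on $L$.

By Proposition 3.1 and (3), $0<H\le C/t$ on $(0,1]$. So $\int_{t/2}^t|Y|^2\le C/t$, and
$$|u(t)-u(t/2)|\le C_0\qquad(0<t\le1).\tag{18}$$
Put $U=4C_0$. For a small constant $\epsilon>0$, let $t_1\le\epsilon$ be maximal such that $a_1\le1$ and $u\le U$ on $(0,t_1]$. On this interval $a_2\ge1$ leads and increases, $\dot u>0$, and $E_1\ge e^{-U}$.

By Lemma 2.1, $|P_i|\le C$. So (5) gives $v_2,v_3\le Ct$, and therefore $Y_2+Y_3\le Ct$. It also gives
$$\dot a_1=A_1-\cosh u+\frac{a_1^2}{2E_1}\le\frac n2+C\int_0^ta_1+Ca_1^2 .$$
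Hence $a_1\le nt/2+Ct^3$, which is less than $1$ if $\epsilon$ is small.

The positive function $z=a_1\dot u/u$ tends to $2$ as $t\to0$. By (4),
$$a_1\dot z=\frac{2\sinh u}{u}\Big(2\cosh u-\frac{a_1^2}{E_1}\Big)-z^2-a_1z(Y_2+Y_3)\ \ge\ 4-z^2-Ct^2(1+z).$$
It follows that $z\ge2-Ct^2$, and so
$$(\log u)^\cdot\ge\frac4{nt}-Ct\quad\text{on }(0,t_1].\tag{19}$$
For small $\epsilon$ the right side is at least $1/(2t)$. If $u(t_1)=U$, then $u(t_1/2)\le U/\sqrt2$, contradicting (18). Thus $t_1=\epsilon$. Integrating (19) gives $U\ge u(\epsilon)\ge c\,p\,\epsilon^{4/n}$. ∎

**Proposition 7.2.** *The map $\Pi:\mathcal C_n\to\mathbb R^2$ is proper.*

*Proof.* Consider a sequence of PE solutions with $p\ge0$ and all $\alpha_i/\alpha_j\le K$. By Lemma 2.3(c),
$$\max_l a_l\le Ka_3\quad\text{for all }t.\tag{20}$$

First we bound $h$. By (3), $H\le3\coth t$. So Lemma 2.3(a) shows that the leader has $Y_i\ge c$ for $t\ge1$, with $c$ universal. Thus $\max_l a_l\ge he^{c(t-1)}$ for all $t$.

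While $a_2$ leads, $V(Y_1-Y_2)$ is at most its initial value $nh^2/2$. Therefore
$$\Big(\frac{a_1}{a_2}\Big)^{\cdot}\le\frac{2h^2}{a_2^2a_3}\le\frac{2Kh^2}{a_2^3},\qquad\text{so}\qquad \frac{a_1}{a_2}\le\frac{CK}h .$$
If $h>CK$, then $a_2$ leads forever, and $1/K\le\alpha_1/\alpha_2\le CK/h$. Hence $h$ is bounded.

By Lemma 7.1, a subsequence converges to some $(h_\infty,p_\infty)$. The metrics $h^{-2}g$ converge to the regular solution with parameters $(\lambda,h,p)=(3h_\infty^2,1,p_\infty)$. This limit is complete by Proposition 3.1, and it satisfies (20).

Suppose $h_\infty=0$. If $n=4$, the limit is Atiyah–Hitchin by Theorem A. On that metric $a_2/a_3\to\infty$, contradicting (20).

If $n=1$, the limit is Taub-bolt. On that metric there is a time at which $a_1/a_2<1/K$ and $Y_2>Y_1$. The same then holds far along the sequence. By Lemma 2.3, $a_1/a_2$ decreases from that time on, contradicting $\alpha_1/\alpha_2\ge1/K$.

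So $h_\infty>0$. By (20) and Lemma 2.3(c), the limit is not ACH. Hence $(h_\infty,p_\infty)\in\mathcal C_n$. ∎

### The degree

**Lemma 7.3.** *On $\mathcal C_n$, the function $\log(\alpha_2/\alpha_3)$ has the sign of $p$. For $p=0$, the solution is PE if and only if $6h^2>n-2$, and then*
$$\frac{\alpha_2^2}{\alpha_1^2}=\frac{(6h^2+2)^2-n^2}{4n^2h^2}.\tag{21}$$

*Proof.* Let $p>0$. Then $u$ and $D=w_2-w_3$ are positive for small $t$. As long as $D\ge0$, (8) gives $\dot u\ge-2m_2u$, so $u$ stays positive.

Suppose $D$ has a first zero. There $w_2=w_3$. This common value is not negative, by Proposition 3.1. It is not zero either, since otherwise $D\equiv0$ by Lemma 2.1. From $\dot w_i=w_jw_k-w_i^2+w_i(m_i-\nu_i)$ we get, at that time,
$$\dot D=2w_2(m_2-m_3)>0,$$
which is impossible at a first zero.

So $(\log u)^\cdot\ge-2m_2$ for all $t$. Since $m_2$ is integrable at infinity, $\alpha_2>\alpha_3$. The case $p<0$ is symmetric.

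Now let $p=0$. Then (5) gives $\dot A_2=(v_1-m_2)A_2$ and $\dot B_2=(w_1+m_2)B_2$. So $A_2B_2/a_1^2$ is constant. Its value at $t=0$ is $4h^2P_2(0)Q_2(0)/n^2$, which is the right side of (21). On a PE end its limit is $\alpha_2^2/\alpha_1^2$.

Conversely, if this constant is positive, then $B_2=B_3>0$ for all $t$, so the solution is complete. It is not ACH, because the leader of an ACH end would have to be $a_1$, contradicting (14). ∎

*Proof of Theorem C(1).* The proper map $\Pi:\mathcal C_4\to\mathbb R^2$ has a Brouwer degree that is independent of the target point.

For $n=4$, the right side of (21) is $\frac3{16}(3h^2+2-h^{-2})$. This increases from $0$ to $\infty$ on $h>1/\sqrt3$. By Lemma 7.3, $\Pi^{-1}(0,0)$ is a single point $(h_0,0)$.

On a small circle about this point, the linear homotopy from $\Pi$ to $(h-h_0,p)$ has no zero. Indeed, the second components have the same sign when $p\ne0$, and the first components have the same sign when $p=0$. So $\deg\Pi=1$, and $\Pi$ is onto.

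Finally, every invariant metric on $SU(2)/\mathbb Z_4$ is diagonalised by the right action of the circle containing $\mathbb Z_4$. This action extends to $\mathcal O(-4)$. ∎

### The remaining statements

*Proof of Theorem C(2).* Half conformal flatness on the arc follows from Lemma 2.4. For $p=0$ the solution is PE by Lemma 7.3.

Let $p>0$, and let $(0,t_*)$ be the maximal interval on which $B$ has signs $(+,+,-)$. We claim that all $Q_i>0$ there. On the arc this is clear, since $Q_i\equiv1$.

In the other case, Lemma 2.4 gives $Q_2\ge Q_3\ge Q_1$, and (8) gives $u>0$. Put $G=B_2|B_3|$, so that $G(0)=p^2<\frac13$. As long as $G<\frac13$, the equation $\dot B_1=m_1(B_1-G)$ gives $B_1\ge1$. Hence
$$Q_1\ge\frac{1-G}{E_1}>\frac{2G}{E_1}=2w_2|w_3| .$$
By (8), $\dot u\le w_2+|w_3|$. Therefore
$$\Big(\log\frac{m_2|B_3|}{m_3B_2}\Big)^{\cdot}=2\dot u-\frac{Q_3}{|w_3|}-\frac{Q_2}{w_2}\le0 .$$
The ratio equals $1$ at $t=0$. So $m_2|B_3|\le m_3B_2$, and in particular $|B_3|\le B_2$. Using (5) and $B_1\ge1$, we get
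$$\dot G\le(B_2-|B_3|)(m_2|B_3|-m_3B_2)\le0 .$$
Thus $G<\frac13$ persists, which proves the claim.

All $B_i$ therefore increase on $(0,t_*)$. If $t_*<T$, the function that changes sign at $t_*$ is $B_3$, and the solution is PE.

If $t_*=T$, Theorem B shows that the solution is ACH. Let $a_i$ be its leader, where $\{i,j\}=\{1,2\}$. Then
$$\dot B_3=m_3B_3+\frac{a_3}{a_j}\,w_iB_j\ge c>0$$
for large $t$, because $m_3\to0$, $B_3$ is bounded, $B_j\ge p$, and $a_3/a_j$ and $w_i$ have positive limits. This contradicts $B_3<0$. ∎

*Proof of Theorem C(3).* By Lemma 7.1, $p$ is bounded. By Proposition 3.1, every subsequential limit of $h^{-2}g$ is a complete Ricci-flat regular solution. By §5 it has $|p|=1$ and is the Atiyah–Hitchin metric. ∎

*Proof of Theorem E.* Fix $h$. The set of $p$ giving a complete solution is closed by Proposition 3.1 and bounded by Lemma 7.1. It contains a PE parameter $p\ge0$, by Lemma 7.3 if $n=1$ and by Theorem C(2) if $n=4$. Since $\mathcal C_n$ is open, the set contains an interval of PE parameters. For the same reason, its largest element is positive and not PE. That element is therefore ACH.

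For a Kähler or half conformally flat Einstein metric with $\lambda=3$, one of the triples $P,Q$ is constant, and equal to $(1,1,1)$ or to a permutation of $(3,0,0)$. Here $P_1(0)<0$, and $Q_1(0)<0$ if $n=1$. If $n=4$, the parameter is off the arc $h^2+p^2=1$, because the arc consists of PE metrics. So by Lemma 2.4 the three $Q_i$ are distinct for small $t>0$. In each case the metric is neither Kähler nor half conformally flat.

Finally, for $n=1$ the map $\Pi$ is proper by Proposition 7.2. By Lemma 7.3, a conformal infinity with $\alpha_2=\alpha_3$ satisfies
$$\frac{\alpha_2^2}{\alpha_1^2}=9h^2+6+\frac{3}{4h^2}\ge6+3\sqrt3 .$$
So $\Pi$ is not onto. ∎

## References

[AH] M. Atiyah, N. Hitchin, *The Geometry and Dynamics of Magnetic Monopoles*, Princeton University Press, 1988.

[BB] L. Bérard-Bergery, *Sur de nouvelles variétés riemanniennes d'Einstein*, Publ. Inst. Élie Cartan 6 (1982).

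[Bi] O. Biquard, *Métriques d'Einstein asymptotiquement symétriques*, Astérisque 265 (2000).

[Br] K. Broder, *Cohomogeneity-one Einstein metrics on closed 4-manifolds*, arXiv:2605.24859.

[CDLS] P. Chruściel, E. Delay, J. Lee, D. Skinner, *Boundary regularity of conformally compact Einstein metrics*, J. Differential Geom. 69 (2005).

[Da] B. Dammerman, *Diagonalizing cohomogeneity-one Einstein metrics*, J. Geom. Phys. 59 (2009).

[DS] A. Dancer, I. Strachan, *Kähler–Einstein metrics with SU(2) action*, Math. Proc. Cambridge Philos. Soc. 115 (1994).

[D1] P. Donovan, *Cohomogeneity one 4-dimensional gradient Ricci solitons*, arXiv:2503.15033.

[D2] P. Donovan, *A note on cohomogeneity one Einstein metrics on closed 4-manifolds*, arXiv:2611.05288.

[EW] J.-H. Eschenburg, M. Wang, *The initial value problem for cohomogeneity one Einstein metrics*, J. Geom. Anal. 10 (2000).

[FKS] J. Fine, K. Krasnov, M. Singer, *Local rigidity of Einstein 4-manifolds satisfying a chiral curvature condition*, Math. Ann. 379 (2021).

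[FH] L. Foscolo, M. Haskins, *New $G_2$-holonomy cones and exotic nearly Kähler structures on $S^6$ and $S^3\times S^3$*, Ann. of Math. 185 (2017).

[GP] G. Gibbons, C. Pope, *The positive action conjecture and asymptotically Euclidean metrics in quantum gravity*, Comm. Math. Phys. 66 (1979).

[Hi] N. Hitchin, *Twistor spaces, Einstein metrics and isomonodromic deformations*, J. Differential Geom. 42 (1995).

[LZ] M. Li, R. Zhang, *On the structure and asymptotic geometry of gravitational instantons, I*, arXiv:2612.10407.

[VZ] L. Verdiani, W. Ziller, *Smoothness conditions in cohomogeneity one manifolds*, Transform. Groups 27 (2022).

[W] Q. S. Wang, *Computer-assisted construction of SU(2)-invariant negative Einstein metrics*, Ann. Global Anal. Geom. 69 (2026), article 18; arXiv:2504.21644.
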